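\documentclass[12pt,twoside]{amsart}
\usepackage{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\title[Uniform positivity of direct images]
{Uniform positivity of direct images of pluricanonical bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14E30; Secondary 14D06, 14F18, 14J10}
\keywords{semipositivity theorem, weak positivity, slope inequality,
multiplier ideals, non-vanishing, varieties of general type}

\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Nklt}{Nklt}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cO}{\mathcal O}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\fB}{\mathfrak B}

\newtheorem{thm}{Theorem}[section]
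\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exa}[thm]{Example}
\newtheorem{say}[thm]{}
\newtheorem{step}{Step}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
For a fiber space $f\colon X\to Y$ with fibers of general type and for
$m\geq 2$, we bound the positivity of $f_*\omega_{X/Y}^{\otimes m}$ from
below with constants that depend only on the dimension $n$ of the fibers.
When $Y$ is a curve and this bundle is nonzero, its maximal slope is at most
a constant times its slope, and its degree is comparable to
$m^{n+1}\vol(K_{X/Y})$. These results follow from a non-vanishing theorem
for pluricanonical forms with values in multiplier ideals.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sec1}

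Hodge theory enters the classification of varieties largely through the
semipositivity of direct images (see \cite{fujita}, \cite{kawamata}, and
\cite{viehweg1}). Fujino and Fujisawa \cite{ff} extended the semipositivity
theorem and Koll\'ar's package to analytic simple normal crossing pairs.
For moduli and for heights one also needs to know \emph{how} positive a
direct image is. For fibers of general type, strict positivity is due to
Koll\'ar \cite{kollar-sub}, and effective forms are due to Esnault and
Viehweg (see \cite{ev} and \cite{viehweg2}). The effective constants depend
on a log canonical threshold on the fiber, and this threshold tends to zero
as the volume of the fiber grows.

For families of curves, Noether's formula gives bounds that do not depend
on the genus. In higher dimensions the Riemann--Roch formula contains Chern
numbers of uncontrolled sign. We show that uniform bounds hold nevertheless,
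in every dimension and for every $m\geq 2$.

Throughout this introduction, $f\colon X\to Y$ is a surjective morphism with
connected fibers between smooth projective varieties, unless stated
otherwise. Its general fiber $F$ is of general type and of dimension
$n\geq 1$. We put
\[
\cE_m:=f_*\omega_{X/Y}^{\otimes m}.
\]
The notation $\cG\succeq B$ means that $\cG$, twisted by the $\Q$-divisor
$-B$, is weakly positive (see Definition \ref{def-wp}).

\begin{thm}[Uniform positivity]\label{thm1}
There is a rational number $\delta>0$, depending only on $n$, with the
following property. Let $m\geq 2$ satisfy $\cE_m\ne 0$. Let $A$ be a
$\Q$-divisor on $Y$ such that $K_{X/Y}-f^*A$ is big. Then there is a
subsheaf $\cG\subset \cE_m$ such that
\[
\rank\cG\geq \delta\rank\cE_m
\quad\text{and}\quad
\cG\succeq \delta mA.
\]
\end{thm}

One cannot always take $\cG=\cE_m$, even when $n=1$ (see Example
\ref{exa1}), and the assumption $m\geq 2$ is necessary (see Example
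\ref{exa2}).

When $Y$ is a curve, we write $\mu$ and $\mu_{\max}$ for the slope and the
maximal slope of a vector bundle, and we put
\[
\tau:=\sup\{t\in\mathbb R\mid K_{X/Y}-tF\text{ is pseudo-effective}\}.
\]

\begin{thm}[Slope inequalities]\label{thm2}
There is a constant $C>0$, depending only on $n$, such that the following
holds whenever $Y$ is a curve, $m\geq 2$, and $\cE_m\neq 0$.
\begin{itemize}
\item[(i)] $\mu_{\max}(\cE_m)\leq m\tau\leq C\mu(\cE_m)$.
\item[(ii)] $C^{-1}m^{n+1}\vol(K_{X/Y})\leq \deg\cE_m
\leq Cm^{n+1}\vol(K_{X/Y})$.
\end{itemize}
\end{thm}

By (i), the bundle $\cE_m$ is semistable up to a factor that is independent
of its rank. By (ii), the asymptotic Riemann--Roch formula for $\deg\cE_m$
is correct up to a dimensional constant from $m=2$ on. Nothing is assumed
about the singular fibers, the monodromy, or the genus of $Y$.

As a consequence, the determinant line bundles on moduli spaces of stable
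varieties can be compared with the CM line bundle, independently of the
volume.

\begin{cor}[Determinant and CM classes]\label{cor3}
Let $f\colon X\to Y$ be a stable family of relative dimension $n$, in the
sense of \cite{kollar-book}, over a smooth projective variety. Assume that
its general fiber has canonical singularities. Let $m\geq 2$ satisfy
$f_*\omega_{X/Y}^{[m]}\ne 0$, and put
\[
\lambda_m:=c_1\bigl(f_*\omega_{X/Y}^{[m]}\bigr),\qquad
\lambda_{\mathrm{CM}}:=f_*\bigl(K_{X/Y}^{n+1}\bigr).
\]
With $C$ as in Theorem \ref{thm2}, the classes
\[
C\lambda_m-m^{n+1}\lambda_{\mathrm{CM}}
\quad\text{and}\quad
Cm^{n+1}\lambda_{\mathrm{CM}}-\lambda_m
\]
are nonnegative on every curve that meets the locus of canonical fibers.
In particular, they are pseudo-effective.
\end{cor}

All of this rests on the following statement about a single variety. For
the word \emph{prepared}, see Definition \ref{def-prep}. Every variety of
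general type has a prepared model.

\begin{thm}[Non-vanishing with multiplier ideals]\label{thm4}
There is a rational number $0<\eta<1$, depending only on $n$, with the
following property. Let $F$ be a prepared variety of general type of
dimension $n$, with Zariski decomposition $K_F\sim_\Q P+N$. Let $m\geq 2$
satisfy $H^0(F,mK_F)\ne 0$. For an effective $\Q$-divisor
$D\sim_\Q t(m-1)P$, put
\[
V_m(D):=H^0\bigl(F,\cO_F(mK_F)\otimes\cJ((m-1)N+D)\bigr).
\]
\begin{itemize}
\item[(i)] If $t\leq\eta$, then $V_m(D)\neq 0$.
\item[(ii)] If $t\leq\eta/2$, then
$\dim V_m(D)\geq\bigl(\eta(m-1)/2n\bigr)^n\vol(K_F)$.
\end{itemize}
\end{thm}

The divisor $D$ is arbitrary. When $\vol(K_F)$ is large, $D$ can be so
singular that a given form does not lie in $V_m(D)$. We therefore restrict
the given form to a general subvariety of bounded degree, along which $D$
does no harm, and extend it from there to a different form. The point is to
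control the singularities along the \emph{whole} subvariety, and not only
at its generic point. Proposition \ref{prop-sat} does this.

\begin{rem}[Earlier work]\label{rem-earlier}
For $n=1$, the comparison of $\deg\cE_m$ with $K_{X/Y}^2$ is classical. It
comes from Noether's formula and the inequality of Xiao \cite{xiao} and
Cornalba--Harris \cite{ch}. Upper bounds for $\deg \cE_m$ in higher
dimensions were proved by Codogni, Tasin, and Viviani \cite{ctv}. The new
content of Theorem \ref{thm2} is the lower bounds for $\mu(\cE_m)$ and
$\deg\cE_m$.

The step from Theorem \ref{thm4} to Theorem \ref{thm1} follows the method
of Esnault and Viehweg, with Theorem \ref{thm4} in place of their threshold.
Cutting down non-klt centers is due to Angehrn and Siu \cite{as}. The idea
that centers of small degree on a variety of large volume form a fibration
appears in \cite{mckernan} and \cite{gtodorov}. It was developed into a
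lifting principle for pluricanonical forms in \cite{cj} and \cite{cl}.
K\"uchle \cite{kuchle} used many general points to bound the dimension of
adjoint systems from below.

The case $D=0$ of Theorem \ref{thm4} (ii) compares a plurigenus with the
volume. It is close to the lifting principle, and is an analogue of
Hensley's theorem on lattice polytopes \cite{hensley}. We make no claim of
novelty for that case. The applications to families need arbitrary $D$.
\end{rem}

\begin{rem}[What is not proved]\label{rem-limits}
We do not compute the constants. We do not treat fibers of smaller Kodaira
dimension, nor the reducible pairs of \cite{ff}. The motivation of \cite{ff}
is the minimal model program, whose main remaining problem is the
termination of arbitrary sequences of flips (see \cite{hashizume} and
\cite{hw} for recent progress). We have not solved that problem, and our
results do not bear on it.
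\end{rem}

Section \ref{sec2} recalls standard facts on non-klt loci and on weak
positivity. In Section \ref{sec3}, we study covering families of small
degree and prove Proposition \ref{prop-sat}. Section \ref{sec4} is the core
of the paper and contains the proof of Theorem \ref{thm4}. In Section
\ref{sec5}, we deduce Theorems \ref{thm1} and \ref{thm2} and Corollary
\ref{cor3}. Section \ref{sec6} is a supplement with two examples.

We work over $\mathbb C$. Varieties are irreducible and reduced. A
\emph{valuation} is a divisorial valuation. For multiplier ideals and
singularities of pairs we refer to \cite{lazarsfeld} and \cite{km}.

\section{Preliminaries}\label{sec2}

\subsection{Non-klt loci and pluricanonical forms}

\begin{defn}[Non-klt loci]\label{def-nklt}
Let $V$ be a smooth variety and let $\Gamma$ be a $\Q$-divisor on $V$, not
necessarily effective. For a valuation $w$ with a center on $V$, let
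$A_V(w)$ be its log discrepancy, and put
$A_{V,\Gamma}(w):=A_V(w)-w(\Gamma)$. The union of the centers of all $w$
with $A_{V,\Gamma}(w)\leq 0$ is a proper closed subset of $V$, denoted by
$\Nklt(V,\Gamma)$.
\end{defn}

If $\Delta\geq 0$ and $\sigma$ is a nonzero section of a line bundle
$\mathcal L$, then
\begin{equation}\label{eq-support}
\Supp\bigl(\sigma \bmod \mathcal L\otimes\cJ(\Delta)\bigr)
=\Nklt(V,\Delta-\dv\sigma).
\end{equation}

For a nonzero form $\theta\in H^0(V,\ell K_V)$, we write
$[\theta]_V:=\frac1\ell\dv\theta$ and
\[
a(w,\theta):=A_V(w)+w([\theta]_V).
\]
If $w=\ord_E$ on a smooth model $V'$, then $a(w,\theta)-1$ is the
coefficient of $E$ in $[\theta]_{V'}$. Hence $a(w,\theta)$ does not depend
on the model.

\begin{defn}[Prepared varieties]\label{def-prep}
A smooth projective variety $F$ of general type is \emph{prepared} if
$K_F\sim_\Q P+N$, where $P$ is a semiample $\Q$-divisor, $N\geq 0$, and
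$[\theta]_F\geq N$ for every nonzero pluricanonical form $\theta$.
\end{defn}

In this situation $P^n=\vol(K_F)$. Prepared models exist because the
canonical ring is finitely generated \cite{bchm}. If $\pi\colon F'\to F$ is
a birational morphism from a smooth projective variety, then $F'$ is
prepared, with $P'=\pi^*P$ and $N'=\pi^*N+K_{F'/F}$. By \eqref{eq-support},
the space $V_m(\pi^*D)$ on $F'$ equals the space $V_m(D)$ on $F$.

\begin{thm}[{\cite{hm}, \cite{takayama}, \cite{tsuji}}]\label{thm-bir}
There is a positive integer $r=r(n)$ such that $|rK_F|$ defines a birational
map for every smooth projective variety $F$ of general type of dimension
$n$.
\end{thm}

\begin{lem}\label{lem-noether}
For such $F$ and every $m\geq 1$, we have
$h^0(mK_F)\leq (n+1)(r+1)^nm^n\vol(K_F)$.
\end{lem}

\begin{proof}
We may assume that $h^0(mK_F)>0$. Then $|(m+r)K_F|$ defines a birational
map. Its image is nondegenerate and has degree at most
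$(m+r)^n\vol(K_F)$. Hence
\[
h^0(mK_F)\leq h^0((m+r)K_F)\leq (m+r)^n\vol(K_F)+n.
\]
Finally, $1\leq r^n\vol(K_F)$ by Theorem \ref{thm-bir}.
\end{proof}

The next lemma is the method of Angehrn and Siu (see also
\cite[Section 10.4]{lazarsfeld}). It is simpler than usual because we are
free to move the point.

\begin{lem}\label{lem-cut}
Let $L$ be a nef and big $\Q$-divisor on a smooth projective variety $F$ of
dimension $n$. Let $\fB$ be a countable union of proper closed subsets of
$F$. Let $0\leq d<n$, and let $\beta_{d+1},\dots,\beta_n$ be positive
rational numbers. Assume that
\[
L^j\cdot W>(2j/\beta_j)^j
\]
for every subvariety $W\not\subset\fB$ of dimension $j>d$. Then there is an
effective $\Q$-divisor $B\sim_\Q\lambda L$, with
$\lambda\leq\sum_{j>d}\beta_j$, such that $\Nklt(F,B)$ has an irreducible
component of dimension at most $d$ that is not contained in $\fB$.
\end{lem}

\begin{proof}
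Choose $E_0\geq 0$ with $L-E_0$ ample, and add $\Supp E_0$ to $\fB$. The
divisor $H:=L-\frac12E_0$ is ample, and $H-\frac12L$ is nef. Thus
$(\beta_jH)^j\cdot W>j^j$ for every $W$ as in the statement.

There is an effective $\Q$-divisor $\sim_\Q\beta_nL$ with multiplicity
greater than $n$ at a point outside $\fB$. So it is enough to make the
following reduction. Suppose that $B\sim_\Q\lambda L$ is effective and that
$W\not\subset\fB$ is a component of $\Nklt(F,B)$ of dimension $j>d$. We
lower the dimension of $W$ while increasing $\lambda$ by at most $\beta_j$.

After scaling $B$ down, we may assume that $(F,B)$ is log canonical at the
generic point of $W$, and $W$ is still a component of $\Nklt(F,B)$. On a log
resolution there is a prime divisor $E$ that maps onto $W$ and has
$A_{F,B}(\ord_E)=0$. Let $y\in W\setminus\fB$ be a very general point. By
Riemann--Roch on $W$ and Serre vanishing, for $\ell$ large and divisible
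there is $\ell B'\in|\ell\beta_jH|$ with
\[
W\not\subset\Supp B'\quad\text{and}\quad\mult_y(B'|_W)>j.
\]
We may assume that the ideal of $W$ twisted by $\ell\beta_jH$ is globally
generated, and we take $B'$ general with the given restriction to $W$. Then
$(F,B+B')$ is klt outside $\Nklt(F,B)$.

At a general point of the fiber of $E$ over $y$, take a local equation $z_0$
of $E$, and functions $z_1,\dots,z_j$ whose restrictions to $E$ come from
coordinates of $W$ at $y$. The monomial valuation with weights
$(k,1,\dots,1)$ has center $y$ on $F$ and log discrepancy $j$ for $(F,B)$.
For $k\gg 0$, its value on $B'$ is greater than $j$. Hence, for small
rational $\varepsilon>0$, the pair
\[
\bigl(F,(1-\varepsilon)B+B'+\tfrac12\beta_jE_0\bigr)
\]
is not klt at $y$. It is klt at the generic point of $W$, and it is klt off
$W$ near $y$. So a component of its non-klt locus through $y$ is a proper
subvariety of $W$.
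\end{proof}

\subsection{Weak positivity}

Let $\cG$ be a torsion-free coherent sheaf on a smooth projective variety
$Y$, and let $S^{[\alpha]}\cG$ be the reflexive hull of its $\alpha$-th
symmetric power. Recall that $\cG$ is \emph{weakly positive} if, for every
ample divisor $H$ and every $\alpha>0$, the sheaf
$S^{[\alpha\beta]}\cG\otimes\cO_Y(\beta H)$ is generically generated by
global sections for some $\beta>0$. This property passes to direct summands
and to symmetric powers. It can be checked after a finite surjective base
change (see \cite{viehweg1} and \cite[Chapter 2]{viehweg2}).

\begin{defn}\label{def-wp}
For a $\Q$-divisor $B$ on $Y$, we write $\cG\succeq B$ if
$S^{[\alpha]}\cG\otimes\cO_Y(-\alpha B)$ is weakly positive for some
$\alpha>0$ such that $\alpha B$ is integral.
\end{defn}

This condition depends only on the reflexive hull of $\cG$. On a curve, it
implies that every quotient bundle of $\cG$ has slope at least $\deg B$.

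\begin{thm}[{\cite[Theorem III]{viehweg1}}]\label{thm-wp}
If $f\colon X\to Y$ is a surjective morphism of smooth projective varieties,
then $f_*\omega_{X/Y}^{\otimes k}$ is weakly positive for every $k\geq 1$.
\end{thm}

We will use the following well-known twisted form.

\begin{lem}\label{lem-twist}
Let $f$ be as in Theorem \ref{thm-wp}. Let $M$ be a divisor on $X$ with
$M\sim_\Q\Delta+f^*B$, where $B$ is a $\Q$-divisor on $Y$, and $\Delta$ has
simple normal crossing support and coefficients in $[0,1)$. Then
$f_*\cO_X(K_{X/Y}+M)\succeq B$.
\end{lem}

\begin{proof}
Take a Bloch--Gieseker covering $\nu\colon Y'\to Y$ such that $\nu^*B$ is
$\Q$-linearly equivalent to an integral divisor $B'$. We choose it in
general position. By Kleiman's transversality theorem, $Y'$ and
$X':=X\times_YY'$ are then smooth, and the pull-back of $\Delta$ has simple
normal crossing support and the same coefficients.

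By flat base change, we may therefore assume that $B$ is integral. After
twisting, we may assume that $B=0$. Let $Z$ be a resolution of the cyclic
cover associated with $M\sim_\Q\Delta$. Then $f_*\cO_X(K_{X/Y}+M)$ is a
direct summand of the direct image of $\omega_{Z/Y}$, and we apply Theorem
\ref{thm-wp} to the components of $Z$.
\end{proof}

\section{On covering families of small degree}\label{sec3}

In this section, we show that the non-klt locus of a small divisor is a
union of members of any covering family of small degree. We begin with a
statement about smooth morphisms.

\begin{say}\label{say-gauss}
Let $g\colon V\to T$ be a smooth projective morphism of smooth varieties
with connected fibers. Let $Q$ be a prime divisor on a smooth variety $T'$
with a birational morphism to $T$. Then $V\times_TQ$ is a prime divisor on
$V\times_TT'$, and we denote its valuation by $w_Q$. The center of $w_Q$ on
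$V$ is the full preimage of the center of $Q$ on $T$.

The restriction to $\mathbb C(T)$ of a valuation $w$ with a center on $V$ is
either trivial or of the form $b\ord_Q$ with $b>0$. In the second case, the
center of $w_Q$ is the union of all fibers that meet the center of $w$.
\end{say}

\begin{lem}\label{lem-gauss}
In \ref{say-gauss}, let $d\geq 1$ be the relative dimension and let $H$ be a
relatively very ample divisor. Let $\Theta\geq 0$ be a $\Q$-divisor on $V$
such that $\Theta\cdot H^{d-1}\cdot G<1$ for a fiber $G$. If
$A_{V,\Theta}(w)\leq 0$, then $w|_{\mathbb C(T)}=b\ord_Q$ for some $Q$ and
some $b>0$, and $A_{V,\Theta}(w_Q)\leq 0$.
\end{lem}

\begin{proof}
An effective $\Q$-divisor of degree less than one on a fiber has
multiplicity less than one at every point. Multiplicity does not decrease
under restriction, and a divisor of multiplicity less than one on a smooth
variety is klt. Hence $(V,\Theta)$ is klt along every fiber not contained in
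$\Supp\Theta$. In particular, $w$ is nontrivial on $\mathbb C(T)$.

Put $V':=V\times_TT'$ and $Q':=V\times_TQ$. After shrinking $T'$ around the
generic point of $Q$, the divisor $Q$ is smooth, and the crepant pull-back
of $\Theta$ has the form
\[
\bigl(1-A_{V,\Theta}(w_Q)\bigr)Q'+\Theta',
\]
where $\Theta'\geq 0$ contains no fiber in its support. The divisor
$\Theta'$ has degree less than one on the fibers. As above, $(V',\Theta')$
and $(Q',\Theta'|_{Q'})$ are klt. By inversion of adjunction
\cite[Theorem 5.50]{km}, the pair $(V',Q'+\Theta')$ is plt. Therefore
\[
0\geq A_{V,\Theta}(w)=A_{V',Q'+\Theta'}(w)+b\,A_{V,\Theta}(w_Q)
\geq b\,A_{V,\Theta}(w_Q).\qedhere
\]
\end{proof}

\begin{say}\label{say-setup}
Until the end of Section \ref{sec4}, we fix a prepared variety $F$ of
dimension $n$, an integer $m\geq 2$, and a nonzero form
$s\in H^0(F,mK_F)$. We put
\[
L:=(m-1)P,\qquad \Gamma:=(m-1)N-\dv s,
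\]
and, for an effective $\Q$-divisor $B$ on $F$,
\[
Z(B):=\Nklt(F,\Gamma+B).
\]
By \eqref{eq-support}, $Z(B)$ is the set of points at which $s$ does not lie
in $\cJ((m-1)N+B)$. Note that $\Supp N\subset\Supp\dv s$.
\end{say}

\begin{defn}[Covering families]\label{def-cov}
A \emph{covering family of dimension $d$} consists of
\begin{itemize}
\item a smooth projective morphism $g\colon U\to T$ of smooth
quasi-projective varieties, with connected fibers of dimension $d$, and
\item a dominant, generically finite morphism $\pi\colon U\to F$ that maps
the fibers of $g$ birationally onto pairwise distinct subvarieties.
\end{itemize}
Its \emph{degree} is $(\pi^*L)^d\cdot G$, where $G$ is a fiber of $g$. With
$R:=K_U-\pi^*K_F$ the ramification divisor, we put
\[
Z_U(B):=\Nklt\bigl(U,\pi^*(\Gamma+B)-R\bigr).
\]
\end{defn}

\begin{lem}\label{lem-vg}
There is a countable union $\fB_0$ of proper closed subsets of $F$ with the
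following property. For every subvariety $W\not\subset\fB_0$, there is a
covering family of dimension $j=\dim W$ and degree $L^j\cdot W$.
\end{lem}

\begin{proof}
Consider the countably many irreducible components of the open part of the
Hilbert scheme that parametrizes subvarieties. Let $\fB_0$ be the union of
the closures of the images of those universal families that do not dominate
$F$. If $W\not\subset\fB_0$, then $W$ is a member of a dominating family. We
cut its base by general hyperplanes down to dimension $n-j$, resolve the
total space, and shrink the base.
\end{proof}

\begin{prop}\label{prop-sat}
For every $v\geq 1$ there is a rational number $0<c(n,v)\leq\frac12$,
depending only on $n$ and $v$, with the following property. Let a covering
family have degree at most $v$. Then, after replacing $T$ by a dense open
subset that does not depend on $B$, the set $Z_U(B)$ is a union of fibers of
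$g$ for every effective $\Q$-divisor $B\sim_\Q tL$ with $t\leq c(n,v)$.
\end{prop}

\begin{proof}
There is nothing to prove if $d=0$, so let $d\geq 1$.

\setcounter{step}{0}
\begin{step}\label{step-model}
We first construct a bounded model of the family.

Let $\varphi$ be the birational map defined by $|rK_F|$. It maps $\pi(G)$
birationally onto its image when $G$ is a general fiber. On a resolution of
$\varphi$, the divisor $rP$ is $\Q$-linearly equivalent to the sum of the
moving part of $|rK_F|$ and an effective divisor. Both $rP$ and the moving
part are nef. Thus
\[
1\leq\deg\varphi(\pi(G))\leq r^d(\pi^*P)^d\cdot G\leq \frac{r^dv}{(m-1)^d}.
\]
In particular,
\begin{equation}\label{eq-m}
m-1\leq rv.
\end{equation}
By a general linear projection, the generic fiber of $g$ is birational over
$\mathbb C(T)$ to a geometrically integral hypersurface of degree at most
$r^nv$ in $\mathbb P^{d+1}$.

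By Noetherian induction, the parameter space of such hypersurfaces has a
finite stratification with the following property. Over each stratum, the
universal family has a simultaneous projective resolution with a relatively
very ample divisor $H$. Choose an integer $\kappa\geq 1$ that bounds
$K\cdot H^{d-1}$ on the fibers of all these resolutions, for all $d\leq n$.
It depends only on $n$ and $v$.

After shrinking $T$, we obtain by pull-back a smooth projective morphism
$V\to T$ that is birational to $U$ over $T$. Since $U$ and $V$ are smooth
and proper over $T$, every pluricanonical form on $F$ gives a regular
pluricanonical form on $V$, which we denote by the same letter. We shrink
$T$ further so that
\begin{itemize}
\item[(a)] $U$ and $V$ have a common open subset that meets every fiber, and
\item[(b)] neither $\Supp[s]_V$ nor $\Supp\pi^*[s]_F$ contains a fiber.
\end{itemize}
By (a), the valuations $w_Q$ of \ref{say-gauss} are the same for $U$ and for
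$V$. We take a positive rational number $c(n,v)\leq 1/(2\kappa rv)$.
\end{step}

\begin{step}
We now compare log discrepancies on $U$ and on $V$.

Let $B\sim_\Q tL$ be effective with $t\leq c(n,v)$, and put $u:=t(m-1)$.
Then $B=u([\theta]_F-N)$ for some pluricanonical form $\theta$ on $F$, and
\[
\Gamma+B=(m-1-u)N+u[\theta]_F-m[s]_F.
\]
Let $w$ be a valuation with a center on $U$, or equivalently on $V$. Let
$\ell(w)$ be its log discrepancy for $(U,\pi^*(\Gamma+B)-R)$. Since
$[\sigma]_U=\pi^*[\sigma]_F+R$ for $\sigma=s,\theta$, we have
\[
\ell(w)=(1+u)\,a(w,s)-u\,a(w,\theta)
+(m-1-u)\,w\bigl(\pi^*([s]_F-N)\bigr).
\]
We compute $a(w,s)$ and $a(w,\theta)$ on $V$, and put
$\Theta:=u[\theta]_V\geq 0$. This gives
\begin{equation}\label{eq-compare}
\ell(w)=A_{V,\Theta}(w)+(1+u)\,w([s]_V)
+(m-1-u)\,w\bigl(\pi^*([s]_F-N)\bigr).
\end{equation}
The last two terms are nonnegative. By (b), they vanish when $w=w_Q$.

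By \eqref{eq-m}, the degree of $\Theta$ on the fibers of $V\to T$ is at most
$u\kappa\leq\frac12$. Suppose that $\ell(w)\leq 0$. Then
$A_{V,\Theta}(w)\leq 0$ by \eqref{eq-compare}. By Lemma \ref{lem-gauss}, $w$
restricts to $b\ord_Q$ for some $Q$, and
\[
\ell(w_Q)=A_{V,\Theta}(w_Q)\leq 0.
\]
So $Z_U(B)$ contains the center of $w_Q$, which is the union of all fibers
of $g$ that meet the center of $w$.\qedhere
\end{step}
\end{proof}

\section{Proof of Theorem \ref{thm4}}\label{sec4}

We keep the notation of \ref{say-setup}.

\begin{proof}[Proof of Theorem \ref{thm4}]
Steps \ref{s1} to \ref{s4} prove (i), and Step \ref{s5} proves (ii).

\setcounter{step}{0}
\begin{step}\label{s1}
We choose the constants and a covering family.

Put $v_0:=1$ and $c_0:=\frac12$. For $j=1,\dots,n$, define inductively
\[
\beta_j:=\frac{c_{j-1}}{2n},\qquad
v_j:=\Bigl(\frac{2j}{\beta_j}\Bigr)^j,\qquad
c_j:=\min\{c_{j-1},c(n,v_j)\}.
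\]
Put $\eta:=c_n/2$. These numbers depend only on $n$.

Let $d$ be the largest integer for which there is a covering family of
dimension $d$ and degree at most $v_d$. It exists because the points of $F$
form such a family of dimension $0$. Fix such a family $(g,\pi)$, and shrink
$T$ as in Proposition \ref{prop-sat}. Then
\begin{equation}\label{eq-union}
Z_U(B)\text{ is a union of fibers of $g$ whenever }
0\leq B\sim_\Q t'L\text{ with }t'\leq c_d.
\end{equation}
By Lemma \ref{lem-vg} and the maximality of $d$, we have
\begin{equation}\label{eq-large}
L^j\cdot W>v_j\quad\text{for every subvariety $W\not\subset\fB_0$ of
dimension $j>d$.}
\end{equation}

Let $D\sim_\Q tL$ be effective with $t\leq\eta$. If $d=n$, then $T$ is a
point and $\pi$ is birational. The proper subset $Z_U(D)$ is then empty by
\eqref{eq-union}, so that $s\in V_m(D)$. From now on we assume that $d<n$.
\end{step}

\begin{step}\label{s2}
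We construct an auxiliary divisor.

Let $F^\circ\subset F\setminus\Supp(\dv s+D)$ be a dense open subset over
which $\pi$ is finite and \'etale. By \eqref{eq-large}, we can apply Lemma
\ref{lem-cut} with $\fB:=\fB_0\cup(F\setminus F^\circ)$. We obtain an
effective divisor $B\sim_\Q\lambda L$ and an irreducible component $W$ of
$\Nklt(F,B)$ such that
\[
\lambda\leq\sum_{j>d}\beta_j\leq\frac{c_d}2,\qquad
\dim W\leq d,\qquad W\cap F^\circ\neq\emptyset.
\]
Since $\lambda+t\leq c_d$, property \eqref{eq-union} applies to both $D$ and
$B+D$. Over $F^\circ$, the set $Z_U(D)$ is empty and $Z_U(B+D)$ is the
preimage of $\Nklt(F,B)$.
\end{step}

\begin{step}\label{s3}
We show that $\pi$ is birational, and we isolate one fiber.

Let $x\in W\cap F^\circ$ be a point on no other component of $\Nklt(F,B)$,
and let $p\in\pi^{-1}(x)$. Then $p\in Z_U(B+D)$. By \eqref{eq-union}, the
fiber $G$ of $g$ through $p$ lies in $Z_U(B+D)$. Hence $\pi(G)$ is a
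$d$-dimensional subvariety of $\Nklt(F,B)$ through $x$, so $\pi(G)=W$.

Distinct fibers have distinct images. So $G$ does not depend on $x$ or $p$,
and $\pi^{-1}(x)\subset G$. Since $G\to W$ is birational, $\pi^{-1}(x)$ is a
single point for general $x\in W$. As $\pi$ is finite and \'etale over $x$,
it is birational.

Choose a smooth projective compactification $F'$ of $U$ to which $\pi$
extends. We replace $F$ by $F'$, and $B$ and $D$ by their pull-backs. By the
remarks after Definition \ref{def-prep}, this does not change $V_m(D)$, and
it replaces $\Gamma$ by its crepant pull-back. Now $U$ is an open subset of
$F$, and $Z_U(\cdot)=Z(\cdot)\cap U$.

The set $Z_U(B+D)$ is a union of fibers, and it coincides with $G$ near $p$.
So $g(G)$ is an isolated point of its image in $T$. Since $G$ is projective
and $U$ is open, we conclude that
\begin{equation}\label{eq-iso}
G\text{ is a connected component of }Z(B+D).
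\end{equation}
The set $Z_U(D)$ is also a union of fibers, and it does not contain $p$.
Thus
\begin{equation}\label{eq-disj}
G\cap Z(D)=\emptyset.
\end{equation}
\end{step}

\begin{step}\label{s4}
We lift a form from $G$.

Put
\[
\cJ_1:=\cJ((m-1)N+D),\qquad \cJ_2:=\cJ((m-1)N+B+D)\subset\cJ_1.
\]
The $\Q$-divisor
\[
mK_F-\bigl(K_F+(m-1)N+B+D\bigr)\sim_\Q(1-\lambda-t)L
\]
is nef and big. By the Nadel vanishing theorem, the map
\[
H^0(F,mK_F)\to H^0\bigl(F,\cO_F(mK_F)\otimes\cO_F/\cJ_2\bigr)
\]
is surjective. The image of $s$ has support $Z(B+D)$. By \eqref{eq-iso},
the target therefore has a nonzero element that equals the image of $s$ near
$G$ and is zero outside $G$. Let $s'\neq 0$ be a lift of it.

Outside $G$, the form $s'$ lies in $\cJ_2\subset\cJ_1$. Along $G$, the form
$s'-s$ lies in $\cJ_2$, and $s$ lies in $\cJ_1$ by \eqref{eq-disj}. Hence
$s'\in V_m(D)$. This proves (i).
\end{step}

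\begin{step}\label{s5}
We count sections.

Let $t\leq\eta/2$ and $h:=\dim V_m(D)$. Choose points $x_1,\dots,x_h$ such
that no nonzero element of $V_m(D)$ vanishes at all of them. Suppose that
$hn^n<(\eta/2)^nL^n$. By asymptotic Riemann--Roch, there is an effective
divisor $D'\sim_\Q\frac\eta2L$ with $\mult_{x_i}D'\geq n$ for all $i$.

Every element of $V_m(D+D')\subset V_m(D)$ vanishes at all the $x_i$. So
$V_m(D+D')=0$, which contradicts (i). Therefore
\[
h\geq\Bigl(\frac{\eta}{2n}\Bigr)^nL^n
=\Bigl(\frac{\eta(m-1)}{2n}\Bigr)^n\vol(K_F).\qedhere
\]
\end{step}
\end{proof}

\section{Proofs of Theorems \ref{thm1} and \ref{thm2} and Corollary
\ref{cor3}}\label{sec5}

\begin{proof}[Proof of Theorem \ref{thm1}]
We put
\[
\delta:=\min\Bigl\{\frac\eta4,\ \frac{(\eta/4n)^n}{(n+1)(r+1)^n}\Bigr\},
\qquad u:=\delta m.
\]
Since $m\leq 2(m-1)$, we have $u\leq\eta(m-1)/2$.

\setcounter{step}{0}
\begin{step}
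We choose two divisors on $X$.

By \cite{bchm}, there is $k_0$ such that $\bigoplus_j\cE_{jk_0}$ is
generated by $\cE_{k_0}$ over a dense open subset of $Y$. Fix an ample
divisor $H$ on $Y$. For a positive integer $\alpha$, put
\[
\varepsilon:=\frac1{k_0\alpha},\qquad
\varepsilon':=\frac{(m-1-u)\varepsilon}u.
\]
Take $\alpha$ so large that $K_{X/Y}-f^*(A+\varepsilon'H)$ is big, and
choose
\[
0\leq\Delta_1\sim_\Q K_{X/Y}-f^*(A+\varepsilon'H).
\]

By Theorem \ref{thm-wp}, there is $\beta$ such that
$S^{[\alpha\beta]}\cE_{k_0}\otimes\cO_Y(\beta H)$ is generically generated.
We may replace $\beta$ by a multiple, so we assume that
$k:=k_0\alpha\beta>m$. By the multiplication map,
$\cE_k^{**}\otimes\cO_Y(\beta H)$ is generically generated. Hence there is
an effective divisor $\Xi$ on $X$, whose image in $Y$ has codimension at
least two, such that the linear system
\[
|kK_{X/Y}+\beta f^*H+\Xi|
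\]
restricts onto $|kK_F|$ for a general fiber $F$.

We may replace $X$ by a higher smooth model, adding the relative canonical
divisor to the pull-back of $\Delta_1$. This does not change $\cE_m$. So we
may assume that the above linear system is $|M|+kN_X$, where $|M|$ is free
and $N_X+\Delta_1+\Xi$ has simple normal crossing support. Let $M_0\in|M|$
be a general member. By the choice of $k_0$, a very general fiber $F$ is
prepared, with $P=\frac1kM|_F$ and $N=N_X|_F$.
\end{step}

\begin{step}
We define the subsheaf.

Put
\[
\Delta:=u\Delta_1+(m-1-u)\Bigl(N_X+\frac1kM_0-\frac1k\Xi\Bigr).
\]
It has simple normal crossing support. Since $\beta/k=\varepsilon$, the
choice of $\varepsilon'$ gives
\[
(m-1)K_{X/Y}\sim_\Q\Delta+f^*(uA).
\]
We apply Lemma \ref{lem-twist} to the divisor
$(m-1)K_{X/Y}-\lfloor\Delta\rfloor$, and obtain
\[
\cG':=f_*\cO_X(mK_{X/Y}-\lfloor\Delta\rfloor)\succeq uA.
\]
Outside $f(\Supp\Xi)$, the sheaf $\cG'$ is contained in $\cE_m$. So
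$\cG:=\cG'\cap\cE_m$ has the same reflexive hull as $\cG'$, and
$\cG\succeq\delta mA$.
\end{step}

\begin{step}
We estimate its rank.

The divisor $\Delta_1|_F\sim_\Q K_F$ is effective. Hence
$D:=u(\Delta_1|_F-N)$ is effective, and $D\sim_\Q uP$. We have
\[
\Delta|_F=(m-1)N+D+\frac{m-1-u}kM_0|_F.
\]
The last term is a general member of a free linear system, with coefficient
less than one. Therefore
\[
\cO_F(-\lfloor\Delta|_F\rfloor)=\cJ((m-1)N+D).
\]
By Theorem \ref{thm4} (ii) and Lemma \ref{lem-noether},
\[
\rank\cG=\dim V_m(D)\geq\Bigl(\frac\eta{4n}\Bigr)^nm^n\vol(K_F)
\geq\delta\,h^0(mK_F)=\delta\rank\cE_m.\qedhere
\]
\end{step}
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $q$ be the genus of $Y$. By Theorem \ref{thm-wp}, every $\cE_k$ is nef.

\setcounter{step}{0}
\begin{step}
We prove (i).

Let $\cE'\subset\cE_m$ be the maximal destabilizing subbundle, and put
$\mu':=\mu_{\max}(\cE_m)$. The bundle $S^j\cE'$ is semistable of slope
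$j\mu'$. Its image in $\cE_{jm}$ is nonzero, and so has slope at least
$j\mu'$. By Riemann--Roch on $Y$, the class
$jmK_{X/Y}-\lfloor j\mu'-q\rfloor F$ is represented by an effective divisor.
Letting $j\to\infty$, we obtain $0\leq\mu'\leq m\tau$.

The second inequality of (i) is clear if $\tau=0$. Otherwise, let $A$ be a
$\Q$-divisor on $Y$ with $\tau/2\leq\deg A<\tau$. The class $K_{X/Y}+bF$ is
big for $b\gg 0$, and $K_{X/Y}-\tau F$ is pseudo-effective. Hence
$K_{X/Y}-f^*A$ is big. Let $\cG$ be as in Theorem \ref{thm1}. Since $\cE_m$
is nef, the quotient $\cE_m/\cG$ has nonnegative degree. Thus
\[
\deg\cE_m\geq\deg\cG\geq\tfrac12\delta m\tau\rank\cG
\geq\tfrac12\delta^2m\tau\rank\cE_m.
\]
\end{step}

\begin{step}
We prove (ii).

We write $a\asymp b$ if each of $a$ and $b$ is at most the other times a
positive constant depending only on $n$. By Theorem \ref{thm4} (ii) with
$D=0$ and by Lemma \ref{lem-noether}, we have
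$\rank\cE_k\asymp k^n\vol(K_F)$ for every $k\geq 2$ with $\cE_k\neq 0$. By
(i), it follows that
\begin{equation}\label{eq-deg}
\deg\cE_k\asymp k^{n+1}\tau\vol(K_F)
\end{equation}
for all such $k$.

Since $\cE_k$ is nef, we have $h^1(Y,\cE_k)\leq 2q\rank\cE_k$. Hence
$h^0(Y,\cE_k)=\deg\cE_k+O(k^n)$. Letting $k\to\infty$ in \eqref{eq-deg}, we
obtain
\[
\vol(K_{X/Y})\asymp\tau\vol(K_F).
\]
Together with \eqref{eq-deg} for $k=m$, this is (ii).\qedhere
\end{step}
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor3}]
The sheaf $\omega_{X/Y}^{[m]}$ is flat over $Y$ and commutes with base
change \cite{kollar-book}. For $m\geq 2$, its higher cohomology on the
fibers vanishes \cite{fujino-slc}. So its direct image is locally free and
commutes with base change. For the first assertion we may therefore assume
that $Y$ is a smooth curve and that the general fiber is canonical.

The pair $(X,X_y)$ is log canonical for every $y\in Y$. So every divisor
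over $X$ whose center lies in a fiber has nonnegative discrepancy. It
follows that $X$ has canonical singularities. Moreover, $K_{X/Y}$ is nef
(see \cite{fujino-moduli} and \cite{px}). For a resolution of $X$ we
therefore have
\[
\deg\cE_m=\deg\lambda_m,\qquad
\vol(K_{X/Y})=\deg\lambda_{\mathrm{CM}}.
\]
The first assertion now follows from Theorem \ref{thm2} (ii). The second
follows from it because a divisor that is nonnegative on all movable curves
is pseudo-effective \cite{bdpp}.
\end{proof}

\section{Supplement: two examples}\label{sec6}

The first example shows that the passage to a subsheaf in Theorem
\ref{thm1} cannot be avoided.

\begin{exa}\label{exa1}
Let $e>0$ be even and let $\gamma\geq 2$. On the Hirzebruch surface
$\mathbb F_e$, let $\sigma$ be the negative section and let $\phi$ be a
fiber. Let $X\to\mathbb F_e$ be the double cover branched along $\sigma$ and
a smooth member of $|(2\gamma+1)(\sigma+e\phi)|$ disjoint from $\sigma$.
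Then $X\to Y=\mathbb P^1$ is a family of curves of genus $\gamma$, and
$2K_{X/Y}$ is the pull-back of $(2\gamma-2)\sigma+(2\gamma-1)e\phi$. Hence
$\cE_2$ has the direct summand
\[
\cO(e)\oplus\cO(2e)\oplus\dots\oplus\cO((2\gamma-1)e).
\]
So $\cE_2$ has a quotient line bundle of degree $e$, while
$2\tau\geq(2\gamma-1)e$. The ratio of the minimal slope of $\cE_2$ to $\tau$
tends to zero as $\gamma\to\infty$.
\end{exa}

The second example shows that the results fail for the Hodge bundle
$\cE_1$.

\begin{exa}\label{exa2}
There are surfaces of general type with $p_g=K^2=1$ that are birationally
double covers of K3 surfaces, and that vary in moduli while the K3 surface
stays fixed (see \cite{atodorov} and \cite{usui}). Take a semistable model
$f\colon X\to Y$ of such a one-parameter family. The holomorphic $2$-forms
on the fibers come from the fixed K3 surface. So $\cE_1$ is the canonical
extension of a flat line bundle with finite monodromy, and $\deg\cE_1=0$.
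On the other hand, $\deg\cE_k>0$ for some $k$ by \cite{kollar-sub}, so
$\tau>0$. Thus Theorem \ref{thm1} and the lower bounds in Theorem \ref{thm2}
are false for $m=1$.
\end{exa}

\end{document}
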